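# Small-time local controllability of the bilinear Schrödinger equation with arbitrarily many lost modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gherdaoui proved that, for the Dirichlet bilinear Schrödinger equation with two controls, a quadratic term can recover in small time one mode lost by the linearized system. We extend this to any number of controls and any number of lost modes, even infinitely many, under a weaker algebraic condition and with the optimal square-root cost. For smooth controls the condition is sharp up to a semidefinite borderline case. As an application, a particle in a moving box is small-time locally controllable up to a global phase.

## 1. Introduction

### 1.1 Setting

We consider, with controls $u(t)\in\mathbb R^r$,
$$i\partial_t\psi=-\partial_x^2\psi-(u(t)\cdot\mu(x))\,\psi\quad\text{on }(0,T)\times(0,1),\qquad \psi(t,0)=\psi(t,1)=0.\tag{1}$$
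Let $A$ be the Dirichlet Laplacian, with eigenvalues $\lambda_j=\pi^2j^2$ and eigenfunctions $\varphi_j=\sqrt2\sin(j\pi x)$, $j\ge1$. Put $\omega_j=\lambda_j-\lambda_1$ and $f_j=\langle f,\varphi_j\rangle$. Let $\mathcal S$ be the unit sphere of $L^2(0,1)$, and let $\mathcal H^a=D(A^{a/2})$, with $\|f\|_a^2=\sum j^{2a}|f_j|^2$.

Fix integers $r\ge1$ and $p,m\ge0$, and set $\sigma=2p+3$ and $s=\sigma+2m$. Throughout, we assume
$$\mu\in H^\sigma((0,1);\mathbb R^r),\qquad \mu^{(2l+1)}(0)=\mu^{(2l+1)}(1)=0\quad(0\le l<p).$$
Define the following vectors of $\mathbb R^r$:
$$\alpha=\mu^{(2p+1)}(0),\quad \beta=\mu^{(2p+1)}(1),\quad b_j^K=\langle\mu\varphi_K,\varphi_j\rangle,\quad a_j=b_j^1 .$$
The set of *lost modes* is $J=\{K\ge1:a_K=0\}$.

We say that (1) is *$m$-STLC* (small-time locally controllable) if the following holds. For all $T,\varepsilon>0$, every $\psi_f\in\mathcal S\cap\mathcal H^s$ close enough to $e^{-i\lambda_1T}\varphi_1$ in $\mathcal H^s$ is reached from $\varphi_1$ at time $T$ by some $u\in H_0^m((0,T);\mathbb R^r)$ with $\|u\|_{H^m}\le\varepsilon$.

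### 1.2 Best previous results

- **No lost mode.** If $|a_j|\ge cj^{-\sigma}$ for all $j$, the linear test gives STLC (Beauchard–Laurent [BL], Bournissou [Bo1]).
- **One lost mode.** Gherdaoui [G1] proves $m$-STLC for $r=2$, $J=\{K\}$ and $|a_j|\ge cj^{-\sigma}$ for $j\ne K$, under bracket conditions recalled in §1.4. Bournissou [Bo3] recovers one mode by a cubic term. For Neumann conditions and one $L^2$ control, Beauchard, Marbach and Perrin [BMP] show that a single lost mode is recovered exactly when the first quadratic drift vanishes.
- **Finitely many lost modes.** For $r=1$, $p=0$ and $|\alpha|\ne|\beta|$, Beauchard and Morancey [BM] prove local controllability in *large* time.
- **Obstructions.** Suppose $r=1$, $K\in J$ and $A_K:=\int\mu'^2\varphi_1\varphi_K\ne0$. Then in small time no $L^2$-small control reaches $(\sqrt{1-\delta^2}\varphi_1+i\,\mathrm{sgn}(A_K)\delta\varphi_K)e^{-i\lambda_1T}$, $\delta>0$ [BM, Theorem 3]. The case $A_K=0$ is left open there. Higher-order and multi-input obstructions are proved in [Bo2, G2].
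- **The moving box.** For $\mu=x-\frac12$ all odd modes are lost. Local controllability holds in $\mathcal H^7$ in *large* time [Be, BC] and fails in small time [C].

Infinitely many lost directions were recovered in small time in [BMa], for a parabolic equation with a nonlinearity designed for that purpose. The recent small-time results [N, BDR] concern global motions of nonlinear Schrödinger equations. To our knowledge, no STLC result was known for (1) with more than one lost mode.

### 1.3 New results

For $K\ge1$ and $0\le n\le 2p+2$, set $\theta_j^K=\lambda_j-\frac12(\lambda_1+\lambda_K)$ and
$$\Gamma_n^K=\sum_{j\ge1}(\theta_j^K)^n\Big(b_j^Ka_j^\top-(-1)^na_j(b_j^K)^\top\Big)\in\mathbb R^{r\times r}.$$
The series converges absolutely by (3) below. The matrix $\Gamma_n^K$ is symmetric for odd $n$ and antisymmetric for even $n$. Parseval's identity and an integration by parts give
$$\Gamma_0^K=0,\qquad \Gamma_1^K=2\int_0^1\mu'\mu'^\top\varphi_1\varphi_K\,dx .$$
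The *order* of $K$ is the least $n\le2p+2$ with $\Gamma_n^K\ne0$, or $\infty$ if there is none. Let $J_n$ be the set of lost modes of order $n$. For finite $n$, let $\mathcal V_n=\operatorname{span}_{\mathbb R}\{\Gamma_n^K:K\in J_n\}$.

> **(H1)** $(\alpha,\beta)\ne(0,0)$. If $\alpha=\pm\beta$, then $J_\infty$ contains no even integer.
>
> **(H2)** For each odd $n\le2p+1$, the only positive semidefinite matrix in $\mathcal V_n$ is $0$.

By (3), the usual assumption that $|a_j|\ge cj^{-\sigma}$ for large $j$ is equivalent to $\alpha\ne\pm\beta$, so it implies (H1). The second part of (H1) excludes, for instance, the case $\mu(1-x)=\mu(x)$, where parity is conserved. The set $J$ may be infinite.

**Theorem A.** *Assume (H1) and (H2). For all $m\ge0$ and $T>0$ there are $\delta,C>0$ with the following property. If $\psi_0,\psi_f\in\mathcal S\cap\mathcal H^s$ and*
$$\varrho:=\|\psi_0-\varphi_1\|_s+\|\psi_f-e^{-i\lambda_1T}\varphi_1\|_s<\delta,$$
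*then some $u\in H^m_0((0,T);\mathbb R^r)$ with $\|u\|_{H^m}\le C\varrho^{1/2}$ steers $\psi_0$ to $\psi_f$ in time $T$. In particular, (1) is $m$-STLC.*

The exponent $\frac12$ is optimal when $J\ne\emptyset$, because a lost component of the solution starting at $\varphi_1$ is $O(\|u\|_{L^2}^2)$.

**Theorem B.** *If $\mathcal V_n$ contains a positive definite matrix for some odd $n\le2p+1$, then (1) is not $m$-STLC for any $m\ge n+1$.*

When a single $\Gamma_n^K$ is definite, this obstruction is due to [BM, Bo2, G2], who need less regular controls. Theorem B allows combinations of modes and shows how sharp (H2) is.

**Corollary C (one control).** *Let $r=1$ and $|\alpha|\ne|\beta|$. Then (1) is $m$-STLC for every $m$ if and only if $\Gamma_1^K=\Gamma_3^K=\dots=\Gamma_{2p+1}^K=0$ for all $K\in J$. If $p=0$, then for each fixed $m\ge0$, (1) is $m$-STLC if and only if $\int\mu'^2\varphi_1\varphi_K=0$ for all $K\in J$.*

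This follows from Theorems A and B, together with [BM, Theorem 3] for the last sentence.

**Corollary D (uniform field and moving box).** *Let $p=0$ and $m\ge0$.*

1. *For $\mu(x)=x-c$ with $c\neq\frac12$, the conclusion of Theorem A holds, although $J=\{3,5,7,\dots\}$.*
2. *Let $\mu(x)=x-\frac12$ and $T>0$. Let $\psi_f\in\mathcal S\cap\mathcal H^{2m+3}$ and $v_f,d_f\in\mathbb R$, with $\varrho=\|\psi_f-\varphi_1\|_{2m+3}+|v_f|+|d_f|$ small enough. Then there are $\phi\in\mathbb R$ and $u\in H^m_0((0,T);\mathbb R)$, with $\|u\|_{H^m}\le C\varrho^{1/2}$, such that the solution starting at $\varphi_1$ satisfies*
$$\psi(T)=e^{i\phi}\psi_f,\qquad\int_0^Tu\,dt=v_f,\qquad\int_0^T(T-t)u\,dt=d_f .$$

In part 2, $u$ is the acceleration of the box, and $v_f,d_f$ are its final velocity and position. Thus Coron's obstruction [C] concerns only the global phase.

We do not decide the cases where (H2) fails only through singular semidefinite matrices, nor those where (H2) holds and (H1) fails.

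### 1.4 Comparison with [G1]

The coefficients $\gamma_l$ and $2A_k^\ell$ of [G1] are the $(1,2)$ and $(\ell,\ell)$ entries of
$$\sum_j\big(P(\theta^K_j)\,b^K_ja_j^\top-P(-\theta^K_j)\,a_j(b^K_j)^\top\big),\tag{2}$$
for $P(\theta)=(\frac{\omega_K}2-\theta)^{\lceil l/2\rceil}(\frac{\omega_K}2+\theta)^{\lfloor l/2\rfloor}$ and $P(\theta)=\theta(\theta^2-\frac{\omega_K^2}4)^{k-1}$ respectively. For $P=\sum P_l\theta^l$, the matrix (2) equals $\sum P_l\Gamma_l^K$.

Hence the bracket hypotheses of [G1] say exactly that the single lost mode has order $n\le2p+1$ and that $\Gamma_n^K$ has zero diagonal. A nonzero symmetric matrix with zero diagonal is indefinite, so Theorem A contains the main theorem of [G1].

It is stronger even for two controls and one lost mode:

- For $n=2k-1$, the condition $A_k^1=A_k^2=0\ne\gamma_n$ is relaxed to $\gamma_n^2>4A_k^1A_k^2$. The reverse strict inequality is an obstruction.
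- The orders $2p+2$ and $\infty$ are covered.
- We need only $\mu\in H^{2p+3}$, instead of $H^{2(p+m)+3}$.

### 1.5 Method

The Brouwer argument of [Bo3, G1] requires finite codimension. We instead construct a *regular zero* of the quadratic term, a classical device in second-order open mapping theorems [Av], [AS, Chapter 20].

First we show that the quadratic term has dense range modulo the linear one. This uses controls oscillating between the eigenfrequencies, an idea used for one mode in [BMP]. Then we find a control at which its differential is onto, by passing through an even eigenstate, in the spirit of the return method as used in [Be, BC].

## 2. Preliminaries

Controls are extended by zero, and $\hat u(\omega)=\int u(t)e^{i\omega t}dt$. "Interval" means nonempty open subinterval of $(0,T)$. For matrices, $M:W=\sum M_{\ell\ell'}W_{\ell\ell'}$. The notation $O(k^{-\infty})$ means $O(k^{-N})$ for every $N$.

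**Lemma 1.** *There is a real $\kappa\ne0$ such that, for $f\in\mathcal H^\sigma$,*
$$j^\sigma\langle\mu f,\varphi_j\rangle=\kappa\big(f'(0)\alpha-(-1)^jf'(1)\beta\big)+\rho_j(f),\qquad\|\rho(f)\|_{\ell^2}\le C\|f\|_\sigma .$$

*Proof.* Let $g=\mu f\in H^\sigma$. The even derivatives of $f$ of order at most $2p+2$ vanish at the endpoints. By Leibniz's formula, at the endpoints we have $g^{(2l)}=0$ for $l\le p$, and $g^{(2p+2)}=(2p+2)\mu^{(2p+1)}f'$. Integrating by parts,
$$\langle g,\varphi_j\rangle=\frac{(-1)^{p+1}\sqrt2}{(j\pi)^\sigma}\Big(g^{(2p+2)}(0)-(-1)^jg^{(2p+2)}(1)+\int_0^1g^{(\sigma)}\cos(j\pi x)\,dx\Big).$$
Bessel's inequality concludes the proof. ∎

Taking $f=\varphi_K$ gives
$$j^\sigma b_j^K=\sqrt2\pi\kappa K\big(\alpha-(-1)^{j+K}\beta\big)+\rho_j(\varphi_K),\qquad\|\rho(\varphi_K)\|_{\ell^2}\le CK^\sigma.\tag{3}$$
We have $|\theta_j^K|\le Cj^2K^2$ and $(\theta_j^K/\lambda_j)^\sigma=1+O(K^{2\sigma}j^{-2})$. Therefore
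$$|\Gamma_n^K|\le CK^{3\sigma},\qquad(\theta_j^K)^\sigma b_j^Ka_j^\top=B_j^K+E_j^K,\qquad\|E^K\|_{\ell^2}\le CK^{3\sigma},\tag{4}$$
where
$$B_j^K=2\pi^{2\sigma+2}\kappa^2K\,\big(\alpha-(-1)^{j+K}\beta\big)\big(\alpha+(-1)^j\beta\big)^\top$$
depends on $j$ only through its parity.

**Lemma 2.** *Assume (H1) and (H2). Then:*

(a) *$1\notin J$;*

(b) *some even $q$ is not in $J$;*

(c) *$(B_1^K,B_2^K)\ne(0,0)$ for every $K\in J_\infty$.*

*Proof.* (a) By (3) and (H1), infinitely many $a_j$ are nonzero. So $\Gamma_1^1=2\sum\omega_ja_ja_j^\top$ is nonzero and positive semidefinite, and (H2) forbids $1\in J$.

(b) Suppose all even modes are lost. Then $\mu\varphi_1$, and hence $\mu$, is symmetric about $\frac12$. Thus $\alpha=-\beta$, and $b_j^2a_j^\top=0$ for every $j$. So $2\in J_\infty$, contradicting (H1).

(c) For odd $K$, the two matrices are positive multiples of $(\alpha\mp\beta)(\alpha\mp\beta)^\top$, which are not both zero. For even $K$, they are positive multiples of $(\alpha\pm\beta)(\alpha\mp\beta)^\top$, and (H1) gives $\alpha\ne\pm\beta$. ∎

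We use the Beurling–Kahane theorem [K, KL] in the following form. If $\Lambda\subset\mathbb R$ is uniformly separated and has upper uniform density zero, then for every interval $I$ the map $f\mapsto\hat f|_\Lambda$ is bounded from $L^2(I;\mathbb C)$ onto $\ell^2(\Lambda)$.

**Lemma 3.** *Let $q\ge1$ and $\Omega=\{\omega_j\}_{j\geq1}\cup\{|\omega_j-\omega_q|\}_{j\geq1}$. For every interval $I$ and integer $l\ge0$, the map $u\mapsto(\hat u|_\Omega,\int tu\,dt)$ is bounded from $H_0^l(I;\mathbb R)$ onto*
$$\Big\{(d_\omega)_{\omega\in\Omega}:\ d_0\in\mathbb R,\ \sum(1+\omega)^{2l}|d_\omega|^2<\infty\Big\}\times\mathbb R .$$
*In particular, it has a bounded right inverse.*

*Proof.* The set $\Omega\cup(-\Omega)$ lies in $\pi^2\mathbb Z$ and has $O(\sqrt R)$ points in any segment of length $R\ge1$. The theorem applied to $u$ and $u^{(l)}$ gives boundedness.

Given $(d_\omega)$, put $d_{-\omega}=\overline{d_\omega}$. Let $P$ be a polynomial of degree $l$ with simple real roots outside $\pi^2\mathbb Z$. Choose $f\in L^2(I)$ with $\hat f(\omega)=P(\omega)d_\omega$ on $\Omega\cup(-\Omega)$ and $\hat f=0$ at the roots of $P$. By the Paley–Wiener theorem, $\hat f/P=\hat v$ with $v\in H_0^l(I)$. Then $u=\operatorname{Re}v$ has the moments $d_\omega$.

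Finally, take a real $w\in H_0^{l+1}(I)$ with $\hat w(0)=-1$ and $\hat w=0$ on $\Omega\setminus\{0\}$. Then $w'$ has zero moments on $\Omega$ and $\int tw'\,dt=1$, so it adjusts the last coordinate. ∎

Let $U=H_0^m((0,T);\mathbb R^r)$ and $A_0=A-\lambda_1$. Let $\Theta(u)=e^{iTA}\psi(T)$, where $\psi$ solves (1) with $\psi(0)=\varphi_1$. The next lemma is the smoothing effect of [BL, Bo1].

**Lemma 4.** *The map $\Theta:U\to\mathcal H^s$ is real-analytic near $0$, and*
$$\Theta(u)=\varphi_1+Lu+D(u,u)+O(\|u\|_{H^m}^3).$$
*Here $(Lu)_j=i\,a_j\cdot\hat u(\omega_j)$, and $D:U\times U\to\mathcal H^s$ is the bounded bilinear map*
$$D(v,u)=i\int_0^Te^{itA_0}(v(t)\cdot\mu)\Psi_u(t)\,dt,\qquad\Psi_u(t)_j=i\int_0^te^{-i\omega_j(t-t')}a_j\cdot u(t')\,dt'.$$

*Proof.* For $F\in L^2(0,T;\mathcal H^\sigma)$, let $\mathcal IF(t)=\int_0^te^{-i(t-t')A_0}\mu_\ell F(t')\,dt'$. Apply Lemma 1, with Bessel's inequality for the boundary terms (recall $\omega_j\in\pi^2\mathbb Z$) and Minkowski's inequality for the remainder. This gives
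$$\Big\|\int_{t_1}^{t_2}e^{itA_0}\mu_\ell F(t)\,dt\Big\|_\sigma\le C\|F\|_{L^2(t_1,t_2;\mathcal H^\sigma)}.$$
So $\mathcal I$ is bounded into $C([0,T];\mathcal H^\sigma)$.

If $F\in H_0^m(0,T;\mathcal H^\sigma)$, integration by parts gives $\partial_t^l\mathcal IF=\mathcal IF^{(l)}$ for $l\le m$. It also gives $|\mathcal IF(T)_j|=\omega_j^{-m}|\mathcal IF^{(m)}(T)_j|$ for $j\ge2$.

Set $\mathcal Z=C^m([0,T];\mathcal H^\sigma)$ and $\mathcal K_u\phi(t)=i\int_0^te^{-i(t-t')A_0}(u\cdot\mu)\phi\,dt'$. Taking $F=u_\ell\phi$, we obtain
$$\|\mathcal K_u\phi\|_{\mathcal Z}+\|\mathcal K_u\phi(T)\|_s\le C\|u\|_{H^m}\|\phi\|_{\mathcal Z}.$$
Hence the Duhamel series $\Theta(u)=\varphi_1+\sum_{l\ge1}e^{iTA_0}(\mathcal K_u^l\varphi_1)(T)$ is a convergent power series in $\mathcal H^s$ for small $u$. Its first terms are as stated. ∎

In coordinates,
$$D(v,u)_K=-\sum_j\iint_{t'<t}e^{i\omega_K(t+t')/2}\,e^{-i\theta_j^K(t-t')}\,(b_j^K\cdot v(t))\,(a_j\cdot u(t'))\,dt'\,dt.\tag{5}$$
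By Cauchy–Schwarz, $\sum_j|b_j^K||a_j|\le C$ uniformly in $K$. We extend (5) complex-bilinearly.

Let $X=\{f\in\mathcal H^s:\operatorname{Re}f_1=0\}$ and $\mathsf Pf=f-(\operatorname{Re}f_1)\varphi_1$, and put $Q(u)=\mathsf PD(u,u)$. Note that $L(U)\subset X$. For an interval $I$, define the closed subspace
$$\mathcal N_I=\Big\{u\in H_0^m(I;\mathbb R^r):\ \hat u(\omega_j)=0\ \text{for all }j,\ \int tu\,dt=0\Big\}\subset\ker L .$$
If $u\in\mathcal N_I$, then $\Psi_u$ vanishes outside $I$, so $D(v,u)=0$ whenever $v$ vanishes on $I$. In particular,
$$Q(u+u')=Q(u)+Q(u')\qquad\text{for }u\in\mathcal N_I,\ u'\in\mathcal N_{I'},\ I\cap I'=\emptyset.\tag{6}$$

In §§3–5 we assume (H1) and (H2).

## 3. Oscillating controls

Fix $n\in\{1,\dots,2p+2,\infty\}$ and let $J_{\ge n}=\bigcup_{n'\ge n}J_{n'}$. Let $\Pi_n$ and $\Pi_{\ge n}$ be the projections onto the modes in $J_n$ and $J_{\ge n}$. For $K\in J_{\ge n}$ and $\tau\in\mathbb R\setminus\{0\}$, define
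$$\begin{aligned}&\Sigma^K(\tau)=-\Gamma_n^K,&&\gamma=n+1&&\text{if }n<\infty,\\ &\Sigma^K(\tau)=\tfrac14\big(\tau B_1^K-\tau^{-1}B_2^K-(B_1^K+B_2^K)^\top\big),&&\gamma=\sigma+\tfrac12&&\text{if }n=\infty.\end{aligned}$$
Note that $\Sigma^K=0$ for $K\in J_{\ge n}\setminus J_n$.

**Lemma 5.** *Let $I$ be an interval, let $f_1,\dots,f_d\in C_c^\infty(I;\mathbb C^r)$, and let $\tau_1,\dots,\tau_d\in\mathbb R\setminus\{0\}$. Then the vector*
$$\sum_{K\in J_n}\Big(i\sum_{\nu=1}^d\int e^{i\omega_Kt}f_\nu(t)^*\,\Sigma^K(\tau_\nu)f_\nu(t)\,dt\Big)\varphi_K\tag{7}$$
*belongs to the closure of $\Pi_{\ge n}Q(\mathcal N_I)$ in $\mathcal H^s$.*

*Proof.* Let $k$ be a large integer. Constants below do not depend on $k$, $j$ or $K$.

**Step 1: frequencies.** Write $\tau_\nu=\tan(\pi\vartheta_\nu/2)$ with $\vartheta_\nu\in(0,2)\setminus\{1\}$. Set
$$\eta_\nu=\pi^2(2\nu k+\vartheta_\nu)^2+\zeta_\nu,\qquad\zeta\in[0,k^{1/2}]^d .$$
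Consider the numbers $\eta_\nu$, $\eta_\nu+\eta_{\nu'}$, and $\eta_\nu-\eta_{\nu'}$ (the last for $\nu>\nu'$). They lie in a range $[ck^2,Ck^2]$, where the gaps between the $\omega_j$ are of order $k$. Each is a nonconstant affine function of $\zeta$ with integer slopes, varying by at most $2k^{1/2}$.

So the set of $\zeta$ for which one of them is within $k^{1/4}$ of some $\omega_j$ has relative measure $O(k^{-1/4})$. Choose $\zeta$ outside this set.

If $\xi$ or $-\xi$ is one of these numbers, then $k\le|\omega_j-\xi|^4$ and $j^2\le C(|\omega_j-\xi|+k^2)$. Hence
$$|\omega_j-\xi|\ge c\,(jk)^{1/8}\qquad\text{for all }j\ge1.\tag{8}$$

**Step 2: nonresonant terms.** Define the real control
$$v_k(t)=\sum_\nu\eta_\nu^{\gamma/2}\big(f_\nu(t)e^{-i\eta_\nu t}+\bar f_\nu(t)e^{i\eta_\nu t}\big).$$
By (8), $\hat v_k(\omega_j)=O((jk)^{-\infty})$. Also $\int tv_k\,dt=O(k^{-\infty})$. Lemma 3 therefore gives $u_k\in\mathcal N_I$ with $\|u_k-v_k\|_{H^m}=O(k^{-\infty})$. Since $\|v_k\|_{H^m}$ grows polynomially, $Q(u_k)-Q(v_k)\to0$ in $\mathcal H^s$. It suffices to show that $\Pi_{\ge n}Q(v_k)$ converges to (7).

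For $f,g\in C_c^\infty(I;\mathbb C^r)$, the function
$$W_{g,f}(h,\xi)=\int e^{i\xi t}g(t+\tfrac h2)f(t-\tfrac h2)^\top dt$$
is Schwartz in $(h,\xi)$. A change of variables in (5) gives
$$D(ge^{-i\eta't},fe^{-i\eta t})_K=-\sum_j\int_0^\infty e^{-i(\theta_j^K-\frac{\eta-\eta'}2)h}\,(b_j^K)^\top W_{g,f}(h,\omega_K-\eta-\eta')\,a_j\,dh.\tag{9}$$
By (8) and (9), the terms of $D(v_k,v_k)_K$ with $\eta+\eta'\ne0$ are $O((Kk)^{-\infty})$. They tend to $0$ in $\mathcal H^s$.

There remains one term $\eta_\nu^\gamma Z_K$ for each $\nu$. We drop the index $\nu$ and the superscript $K$, and set $W(h)=W_{\bar f,f}(h,\omega_K)$. Since $W_{f,\bar f}(h,\omega_K)=W(-h)^\top$,
$$Z_K=-\sum_j\int_0^\infty\Big(e^{-i(\theta_j-\eta)h}\,b_j^\top W(h)a_j+e^{-i(\theta_j+\eta)h}\,a_j^\top W(-h)b_j\Big)dh.\tag{10}$$
Every Schwartz seminorm of $W$ is $O(K^{-\infty})$. By dominated convergence, it is enough to prove that, for $K\in J_{\ge n}$,
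$$\eta^\gamma Z_K=O(K^{-\infty})\ \text{uniformly in }k,\qquad \eta^\gamma Z_K\xrightarrow[k\to\infty]{}i\,\Sigma^K(\tau):W(0).\tag{11}$$
For $K>k^{1/4}$, the bound follows directly from (10), since $\eta^\gamma\le CK^{8\gamma}$. From now on, $K\le k^{1/4}$.

**Step 3: reduction to a symbol.** Define $x,x_\pm>0$ by $\eta=\pi^2x^2$ and $x_\pm^2=x^2\pm\frac12(1+K^2)$. All three equal $2\nu k+\vartheta+O(k^{-1/2})$, and
$$\theta_j-\eta=\pi^2(j^2-x_+^2),\qquad\theta_j+\eta=\pi^2(j^2+x_-^2).$$
Since $\vartheta\notin\mathbb Z$, there is a small $c>0$ such that
$$|\theta_j\pm z|\ge c\,(j+k)(1+|j-x|)\qquad\text{for }z\in\mathbb C,\ |z-\eta|\le ck.\tag{12}$$
On this disc, define the holomorphic function
$$M(z)=\sum_j\Big(\frac{b_ja_j^\top}{\theta_j-z}+\frac{a_jb_j^\top}{\theta_j+z}\Big).$$
Fix an integer $N>2\gamma$. Integrating by parts $N$ times in (10) and using (12), we get
$$Z_K=\sum_{l<N}\frac{i^{1-l}}{l!}\,M^{(l)}(\eta):W^{(l)}(0)+k^{-N}O(K^{-\infty}).\tag{13}$$
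Expand $(\theta_j\mp z)^{-1}$ as a finite geometric sum. Since $\sigma$ is odd, (4) gives the exact identity
$$M(z)=-\sum_{l<\sigma}\frac{\Gamma_l}{z^{l+1}}+\frac{R(z)}{z^\sigma},\qquad R(z)=\sum_j\Big(\frac{B_j+E_j}{\theta_j-z}-\frac{(B_j+E_j)^\top}{\theta_j+z}\Big).\tag{14}$$
By (12) and Cauchy–Schwarz, $|R(z)|\le CK^{3\sigma}k^{-1/2}$ on the disc. Since $\Gamma_l=0$ for $l<n$, it follows that $\eta^\gamma|M(z)|\le CK^{3\sigma}k^{1/2}$ there. Cauchy's inequalities then give
$$\eta^\gamma|M^{(l)}(\eta)|\le CK^{3\sigma}k^{-1/2}\qquad(1\le l<N).$$
By (13), the proof of (11) reduces to showing
$$|\eta^\gamma M(\eta)|\le CK^{3\sigma},\qquad\eta^\gamma M(\eta)\to\Sigma^K(\tau)\quad\text{for each fixed }K.\tag{15}$$

**Step 4: the limit.** If $n<\infty$, then $\gamma=n+1\le\sigma$, and (14) gives $\eta^\gamma M(\eta)=-\Gamma_n+O(K^{3\sigma}k^{-1/2})$. This proves (15).

If $n=\infty$, then $\eta^\gamma M(\eta)=\pi xR(\eta)$. By (12), the $E_j$ contribute at most $C\sum_j|E_j|/(1+|j-x|)$. This is at most $CK^{3\sigma}$, and it tends to $0$ for fixed $K$ because $E\in\ell^2$.

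For the $B_j$, we use the classical partial fraction expansions over $j\ge1$:
$$\sum_{j\text{ odd}}\frac1{j^2-y^2}=\frac{\pi}{4y}\tan\frac{\pi y}2,\qquad\sum_{j\text{ even}}\frac1{j^2-y^2}=\frac1{2y^2}-\frac{\pi}{4y}\cot\frac{\pi y}2 .$$
Over either parity class we also have $\sum(j^2+y^2)^{-1}=\frac\pi{4y}+O(y^{-2})$.

Apply the first two formulas with $y=x_+$ and the last with $y=x_-$. Since $\tan(\pi x_+/2)=\tau+O(k^{-1/2})$, the $B_j$ contribute $\Sigma^K(\tau)+O(Kk^{-1/2})$. This proves (15). ∎

## 4. Density

**Proposition 6.** *For every interval $I$, the set $Q(\mathcal N_I)+L(U)$ is dense in $X$.*

*Proof.* **Step 1.** We show that, for every $n$ and every interval $I$, the closure of $\Pi_{\ge n}Q(\mathcal N_I)$ contains $\Pi_nX$.

The vectors (7) form a convex cone in $\Pi_nX$, which is a complex space because $1\notin J$. By Lemma 5, it suffices to show that this cone is dense. Suppose it is not. By the Hahn–Banach theorem there is a nonzero sequence $(\Lambda_K)_{K\in J_n}$, with $|\Lambda_K|\le CK^s$, such that
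$$\operatorname{Re}\sum_{K\in J_n}\Lambda_K\,\big(z^*\Sigma^K(\tau)z\big)\,\widehat{\chi^2}(\omega_K)\ge0\tag{16}$$
for all $z\in\mathbb C^r$, $\tau\ne0$ and $\chi\in C_c^\infty(I;\mathbb R)$. Here we took $d=1$ and $f_1=\chi z$. The series converges absolutely by (4).

We claim that
$$\operatorname{Re}\sum_{K\in J_n}\Lambda_K\,(z^*S^Kz)\,\widehat{\chi^2}(\omega_K)=0\qquad\text{for all }z,\chi.\tag{17}$$
Here $S^K=\Gamma_n^K$ if $n<\infty$. If $n=\infty$, the claim is for both families $S^K=B_1^K$ and $S^K=B_2^K$.

- *If $n$ is even*, $\Sigma^K$ is antisymmetric. Replacing $z$ by $\bar z$ changes the sign of the left side of (16).
- *If $n$ is odd*, (16) says that $\sum_K\operatorname{Re}\big(\Lambda_K\widehat{\chi^2}(\omega_K)\big)\Sigma^K$ is positive semidefinite. This matrix lies in the finite-dimensional space $\mathcal V_n$, so it vanishes by (H2).
- *If $n=\infty$*, (16) has the form $\tau c_1-\tau^{-1}c_2-c_0\ge0$ for all real $\tau\ne0$. This forces $c_1=c_2=0$.

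This proves (17). Every $w\in C_c^\infty(I;\mathbb R)$ is a difference of squares, since $4w=(w+\chi)^2-(w-\chi)^2$ when $\chi=1$ on the support of $w$. So (17) holds with $w$ in place of $\chi^2$. By continuity, it holds for all $w\in H_0^l(I;\mathbb R)$ once $l$ is large enough.

By Lemma 3, we may prescribe one value $\hat w(\omega_K)\in\mathbb C$ and make all the others zero. Thus $\Lambda_K\,z^*S^Kz=0$ for all $z\in\mathbb C^r$, that is, $\Lambda_KS^K=0$. By the definition of $J_n$, or by Lemma 2(c) if $n=\infty$, every $\Lambda_K$ is zero. This is a contradiction.

**Step 2.** By Lemma 3, the closure of $L(U)$ contains every element of $X$ whose lost components vanish. So it suffices to approximate the lost components of a given $y\in X$ by those of some $Q(u)$, with $u\in\mathcal N_I$.

Let $\varepsilon>0$. Take disjoint intervals $I_n\subset I$, one for each of the $\sigma$ values of $n$. Using Step 1, choose $u_n\in\mathcal N_{I_n}$ successively for $n=\infty,2p+2,\dots,1$, so that
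$$\Big\|\Pi_{\ge n}Q(u_n)-\Pi_n\Big(y-\sum_{n'>n}Q(u_{n'})\Big)\Big\|_s\le\varepsilon .$$
In particular, $\|\Pi_nQ(u_{n'})\|_s\le\varepsilon$ for $n'<n$. By (6), the control $u=\sum u_n\in\mathcal N_I$ satisfies $\|\Pi_n(Q(u)-y)\|_s\le\sigma\varepsilon$ for every $n$. ∎

## 5. Exact controllability

Let $G(u,w)=Q(u)+Lw$.

**Proposition 7.** *For every interval $I$, there is $\bar u\in\mathcal N_I$ such that the differential of $G:\mathcal N_I\times U\to X$ at $(\bar u,0)$ is onto.*

*Proof.* By Lemma 2(b), choose an even $q$ with $a_q\ne0$. By (3), up to nonzero constant factors,
$$j^\sigma a_j=\alpha+(-1)^j\beta+o(1),\qquad j^\sigma b_j^q=\alpha-(-1)^j\beta+o(1).$$
Since $(\alpha,\beta)\neq(0,0)$, there are $K_0\ge q^2$ and $c>0$ such that
$$\max(|a_K|,|b_K^q|)\ge cK^{-\sigma}\qquad\text{for }K>K_0.\tag{18}$$
Let $X_+=\{f\in X:f_K=0\text{ for }K\le K_0\}$, and let $d<\infty$ be its codimension in $X$. Take disjoint intervals $I_1,\dots,I_{d+3}\subset I$, ordered from left to right.

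**High modes.** By Lemma 3, choose $u_1\in H_0^m(I_1;\mathbb R^r)$ and $u_3\in H_0^m(I_3;\mathbb R^r)$ with
$$\hat u_1(\omega_j)=-\hat u_3(\omega_j)=-i\,\delta_{jq}\,\frac{a_q}{|a_q|^2},\qquad\int tu_1\,dt=\int tu_3\,dt=0.$$
Then $u_0=u_1+u_3$ belongs to $\mathcal N_{I_0}$, where $I_0$ is the convex hull of $I_1\cup I_3$. On $I_2$ we have $u_0=0$ and $\Psi_{u_0}(t)=e^{-i\omega_qt}\varphi_q$. So, for $v\in\mathcal N_{I_2}$,
$$D(u_0,v)=0,\qquad D(v,u_0)_K=i\,b_K^q\cdot\hat v(\omega_K-\omega_q).$$
Consequently,
$$dG(u_0,0)(v,w)=\mathsf P\sum_Ki\big(b_K^q\cdot\hat v(\omega_K-\omega_q)+a_K\cdot\hat w(\omega_K)\big)\varphi_K .$$

The frequencies $\omega_K-\omega_q=\pi^2(K^2-q^2)$ with $K>K_0$ are distinct, and larger than $|\omega_{K'}-\omega_q|$ for all $K'\le K_0$. None of them equals any $\omega_j$, because $K^2-j^2=q^2-1$ implies $2K\le q^2$. By Lemma 3, we can prescribe $\hat v$ at these frequencies, with $v\in\mathcal N_{I_2}$ and $\hat v=0$ on the rest of $\Omega$.

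Let $f\in X_+$. For each $K>K_0$, prescribe
$$\hat w(\omega_K)=-if_K\frac{a_K}{|a_K|^2}\quad\text{if }|a_K|\ge|b_K^q|,\qquad \hat v(\omega_K-\omega_q)=-if_K\frac{b_K^q}{|b_K^q|^2}\quad\text{otherwise},$$
and set all other moments to zero. These data are admissible in Lemma 3 with $l=m$, by (18) and because $s=\sigma+2m$. Then $dG(u_0,0)(v,w)=f$.

**Low modes.** By Proposition 6, choose $(u_i,w_i)\in\mathcal N_{I_i}\times U$, for $4\le i\le d+3$, such that the vectors $G(u_i,w_i)$ form a basis of $X/X_+$. Let $\bar u=u_0+\sum_{i\ge4}u_i$. By (6),
$$dG(\bar u,0)(v,w)=dG(u_0,0)(v,w)\quad(v\in\mathcal N_{I_2}),\qquad dG(\bar u,0)(\tfrac12u_i,w_i)=G(u_i,w_i).$$
So the range of $dG(\bar u,0)$ contains $X_+$ and a complement of $X_+$. ∎

**Lemma 8.** *Let $U,Y$ be real Hilbert spaces, and let $F:U\to Y$ be analytic near $0$, with Taylor expansion $F(u)=Lu+Q(u)+O(\|u\|^3)$. Let $\mathcal N\subset\ker L$ be a closed subspace. Suppose that $G(u,w)=Q(u)+Lw$, defined on $\mathcal N\times U$, has a zero $z_0$ at which $dG$ is onto. Then every small $y\in Y$ equals $F(u)$ for some $u$ with $\|u\|\le C\|y\|^{1/2}$.*

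*Proof.* Since $L$ vanishes on $\mathcal N$, the maps $G_\varepsilon(u,w)=\varepsilon^{-2}F(\varepsilon u+\varepsilon^2w)$ converge to $G$ in $C^1$ on bounded sets as $\varepsilon\to0$. Let $\mathcal R$ be a bounded right inverse of $dG(z_0)$, and set $\Phi_\varepsilon(x)=G_\varepsilon(z_0+\mathcal Rx)$.

There is $\rho>0$ such that, for all small $\varepsilon$, we have $\|\Phi_\varepsilon(0)\|\le\rho$ and $\|d\Phi_\varepsilon-\mathrm{Id}\|\le\frac12$ on the closed ball of radius $4\rho$. By the contraction principle, the image of this ball contains the closed ball of radius $\rho$. For $y\neq0$, take $\varepsilon=(\|y\|/\rho)^{1/2}$ and solve $\Phi_\varepsilon(x)=\varepsilon^{-2}y$. ∎

**Proof of Theorem A.** Let $I=(0,T/2)$ and $I'=(T/2,T)$. Let $\mathcal O$ be the set of points of $\mathcal N_I\times U$ at which the differential of $G|_{\mathcal N_I\times U}$ is onto. It is open, and it is nonempty by Proposition 7. A submersion is an open map, so $G(\mathcal O)$ is a nonempty open subset of $X$.

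By Proposition 6 on $I'$, there are $z'\in\mathcal N_{I'}\times U$ and $z\in\mathcal O$ with $G(z')=-G(z)$. By (6), $G(\,\cdot+z')=G+G(z')$ on $\mathcal N_I\times U$. Hence
$$z_0=z+z'\text{ is a zero of }G:\mathcal N_{(0,T)}\times U\to X\text{ at which }dG\text{ is onto.}\tag{19}$$

Apply Lemma 8 to $F=\mathsf P\Theta$ and $y=\mathsf Pg$, where $g=e^{iTA}\psi_f$. Note that $\|y\|_s\le\|\psi_f-e^{-i\lambda_1T}\varphi_1\|_s$. We obtain $u$ of the required size with $\mathsf P\Theta(u)=\mathsf Pg$. Both $\Theta(u)$ and $g$ lie in $\mathcal S$, and their first coefficients have positive real part. So $\Theta(u)=g$, which proves the theorem when $\psi_0=\varphi_1$.

For general $\psi_0$, steer $\varphi_1$ to $e^{-i\lambda_1T/2}\overline{\psi_0}$ in time $T/2$, with control $u$ and solution $\psi$. Then $e^{-i\lambda_1T/2}\,\overline{\psi(T/2-t)}$ solves (1) with control $u(T/2-t)$, and goes from $\psi_0$ to $e^{-i\lambda_1T/2}\varphi_1$. Concatenate this with a control steering $\varphi_1$ to $e^{i\lambda_1T/2}\psi_f$ in time $T/2$. ∎

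**Proof of Corollary D.** For $\mu=x-c$ we have $\alpha=\beta=1$ and
$$a_1=\tfrac12-c,\qquad a_j=-\frac{8j}{\pi^2(j^2-1)^2}\ \ (j\text{ even}),\qquad a_j=0\ \ (j\ge3\text{ odd}).$$
Moreover $\Gamma_1^K=2\langle\varphi_1,\varphi_K\rangle=0$ for $K\ge2$. If $c\ne\frac12$, then (H1) and (H2) hold, which proves part 1.

For part 2, use two controls $(u^1,u^2)$ and $\mu=(x-\frac12,1)$. Again $J=\{3,5,\dots\}$ and $\Gamma_1^K=0$ on $J$, so (H1), (H2) and (19) hold. Let
$$\mathcal M u=\Big(\int u^1\,dt,\ \int(T-t)u^1\,dt\Big).$$
This map vanishes on $\mathcal N_{(0,T)}$. Since $a_1=(0,1)$, Lemma 3 gives $\mathcal M(\ker L)=\mathbb R^2$.

Add a suitable element of $\ker L$ to the second component of $z_0$. This yields a zero of $(u,w)\mapsto(G(u,w),\mathcal Mw)$ at which the differential is onto $X\times\mathbb R^2$. Apply Lemma 8 to $F=(\mathsf P\Theta,\mathcal M)$ to reach the state $e^{-i\lambda_1T}\psi_f$ with $\mathcal Mu=(v_f,d_f)$. Finally, setting $u^2=0$ only multiplies $\psi(T)$ by $\exp(-i\int u^2\,dt)$. ∎

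## 6. Proof of Theorem B

We follow the drift method of [C, BM, Bo2, G2]. Write $n=2k-1$. Choose a finite set $\mathcal F\subset J_n$ and real numbers $c_K$ such that $\Gamma=\sum_{K\in\mathcal F}c_K\Gamma_n^K$ is positive definite.

Let $T\le1$, and let $u\in H_0^{2k}((0,T);\mathbb R^r)$ with $\|u\|_{H^{2k}}\le\varepsilon\le1$. Constants below do not depend on $T$, $\varepsilon$ or $u$.

Let $u_{[l]}$ be the $l$-th iterated primitive of $u$ vanishing at $0$. Put $V=u_{[k]}\mathbf 1_{(0,T)}$ and $\xi_l=u_{[l+1]}(T)$ for $0\le l<k$. Integration by parts gives
$$\hat u(\omega)=e^{i\omega T}P_\xi(\omega)+(-i\omega)^k\hat V(\omega),\qquad P_\xi(\omega)=\sum_{l<k}(-i\omega)^l\xi_l.\tag{20}$$
Hence $\|u\|_{H^{-k}(\mathbb R)}\le C\mathcal E$, where $\mathcal E=\|V\|_{L^2}+|\xi|$. By interpolation, $\|u\|_{L^2}^2\le C\varepsilon\mathcal E$ and $\|u\|_{L^2}^3\le C\varepsilon\mathcal E^2$. Estimating the Duhamel series in $L^2(0,1)$, we obtain
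$$\|\Theta(u)-\varphi_1-Lu\|_{L^2}\le C\varepsilon\mathcal E,\qquad\|\Theta(u)-\varphi_1-Lu-D(u,u)\|_{L^2}\le C\varepsilon\mathcal E^2.\tag{21}$$

**The quadratic term.** Let $K\in\mathcal F$, and drop the superscript $K$ from $\theta_j$ and $b_j$. By (5),
$$D(u,u)_K=-\tfrac12\iint u(t)^\top\mathcal G(t,t')u(t')\,dt\,dt',\qquad\mathcal G(t,t')=e^{i\omega_K(t+t')/2}g(t-t'),$$
where $g(h)=\sum_je^{-i\theta_jh}b_ja_j^\top$ for $h\ge0$ and $g(h)=g(-h)^\top$ for $h<0$.

Since $2k\le2p+2$, (3) shows that $g$ is $C^{2k}$ on each closed half-line. The jump of $g^{(l)}$ at $0$ is $(-i)^l\Gamma_l^K$, which vanishes for $l<n$. Therefore the derivatives of $\mathcal G$ of order less than $2k$ are bounded, and
$$\partial_t^k\partial_{t'}^k\mathcal G=i\,e^{i\omega_Kt}\,\Gamma_n^K\,\delta(t-t')+\text{a bounded function}.$$
Integrating by parts $k$ times in each variable, and using $\|V\|_{L^1}^2\le T\|V\|_{L^2}^2$, we get
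$$D(u,u)_K=-\frac i2\int_0^Te^{i\omega_Kt}\,V^\top\Gamma_n^KV\,dt+O\big(T\|V\|_{L^2}^2+|\xi|^2\big).\tag{22}$$

**The boundary terms.** We claim that the real-linear map $\xi\mapsto(a_j\cdot P_\xi(\omega_j))_{j\ge1}$ is injective on $(\mathbb R^r)^k$. Suppose that $\xi\ne0$ lies in its kernel, and let $d\le k-1$ be the degree of $P_\xi$. For $K\in\mathcal F$, set
$$\mathcal P(z)=z^{n-2d}\,P_\xi(\tfrac{\omega_K}2-z)\,P_\xi(\tfrac{\omega_K}2+z)^\top=\sum_{l\le n}\mathcal P_lz^l .$$
Its leading coefficient is $\mathcal P_n=\xi_d\xi_d^\top$. Since $\frac{\omega_K}2+\theta_j=\omega_j$, we have $\mathcal P(\theta_j)a_j=0$ and $a_j^\top\mathcal P(-\theta_j)=0$. Hence
$$\xi_d^\top\Gamma_n^K\xi_d=\sum_{l\le n}\Gamma_l^K:\mathcal P_l=\sum_j\big(b_j^\top\mathcal P(\theta_j)a_j-a_j^\top\mathcal P(-\theta_j)b_j\big)=0 .$$
So $\xi_d^\top\Gamma\xi_d=0$, a contradiction. This proves the claim.

By finite dimension, $|\xi|\le C\max_{j\le j_0}|a_j\cdot P_\xi(\omega_j)|$ for some $j_0$. Put $\Delta=\|\Theta(u)-\varphi_1\|_{L^2}$. Then (20) and (21) give $|\xi|\le C(\Delta+\varepsilon\mathcal E+\sqrt T\|V\|_{L^2})$. For small $\varepsilon$, this yields
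$$|\xi|\le C\big(\Delta+(\varepsilon+\sqrt T)\|V\|_{L^2}\big).\tag{23}$$

**Conclusion.** We have $(Lu)_K=0$ for $K\in\mathcal F$, and $e^{i\omega_Kt}=1+O(T)$. Combining (21)–(23), for $T$ and $\varepsilon$ small enough,
$$\operatorname{Im}\sum_{K\in\mathcal F}c_K\Theta(u)_K\le-\tfrac12\int_0^TV^\top\Gamma V\,dt+C(T+\varepsilon)\|V\|_{L^2}^2+C\Delta^2\le C\Delta^2 .$$
Let $g_\tau$ be the $L^2$-normalization of $\varphi_1+i\tau\sum_{K\in\mathcal F}c_K\varphi_K$, which tends to $\varphi_1$ in $\mathcal H^s$ as $\tau\downarrow0$. If $\Theta(u)=g_\tau$, the left side above is asymptotic to $\tau\sum c_K^2$, while $\Delta^2=O(\tau^2)$. This is impossible for small $\tau>0$. Hence (1) is not $m$-STLC for any $m\ge2k=n+1$. ∎
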